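\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{constants}{Constants}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Dist}{\mathfrak D}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dif}{\,\mathrm d}

\title[Smoothed Interpolation and Lipschitz-Free Spaces]
{Smoothed Interpolation and\\ Lipschitz-Free Spaces over Subsets of $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B28, 46B15, 41A65}
\keywords{Lipschitz-free space, metric approximation property, Schauder basis, smoothed interpolant, hierarchical basis}

\begin{document}

\begin{abstract}
Smoothing techniques from finite element exterior calculus are applied to Lipschitz-free Banach spaces. We prove that the free space over every subset of a finite-dimensional Euclidean space, or of a normed plane, has the metric approximation property. This answers a question of Godefroy for these norms. For any other norm on $\R^n$ we obtain the bounded approximation property with constant at most $\sqrt{n-1}$. In addition, we prove that the free space over every subset of $\R^n$ has a Schauder basis, which answers a question of H\'ajek and Perneck\'a.
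\end{abstract}

\maketitle

\section{Introduction}

This article concerns the linear approximation of Lipschitz functions over an \emph{arbitrary} subset $M$ of a finite-dimensional normed space $X$. The natural setting is the \emph{Lipschitz-free space} $\F(M)$, which is the canonical predual of the space of Lipschitz functions over $M$ that vanish at a base point \cite{GK,Weaver}. We study two questions about these spaces. The first goes back to Godefroy (see \cite{Godefroy,ST}): does $\F(M)$ always have the metric approximation property? The second was raised by H\'ajek and Perneck\'a (see \cite{HP,Kaufmann}): does $\F(M)$ always have a Schauder basis? To our knowledge, both have been open even for subsets of the Euclidean plane.

Our main contribution is a positive answer to the first question for Euclidean spaces of every finite dimension and for all normed planes. We also answer the second question in full.
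\medskip

Let us describe the difficulty and the earlier work. A real-valued Lipschitz function over $M$ can be extended to $X$ and mollified without increasing its Lipschitz constant, but this extension is not linear. Whitney's extension is linear, but it increases the Lipschitz constant by a fixed factor. The metric approximation property asks for approximations that are linear, have finite rank, and lose nothing.

Godefroy and Kalton \cite{GK} established this property for $M=X$. For arbitrary $M$, Lancien and Perneck\'a \cite{LP} proved the bounded approximation property, with a constant of order $\sqrt n$ for the Euclidean norm on $\R^n$ and of order $n$ for a general norm. The constant $1$ has been reached under geometric hypotheses, in each case for all norms. Perneck\'a and Smith \cite{PS} treated compact sets with a one-sided condition on the boundary, and thereby all compact convex sets. Smith and Talimdjioski \cite{ST} treated closed $C^1$ submanifolds. If $M$ is compact and purely $1$-unrectifiable, then $\F(M)$ is a separable dual space \cite{AGPP}, and the constant $1$ follows from a theorem of Grothendieck. These results do not cover sets such as the Sierpi\'nski carpet, which contain many curves and have holes at all scales. For general compact metric spaces even the approximation property can fail \cite{GO}.
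\medskip

Our method comes from numerical analysis. Building on \cite{CW}, Licht \cite{Licht} constructed finite element projections that respect partial boundary conditions. He composes an extension, a pullback along a distortion of space, a mollifier of variable radius, and an interpolant. The distortion is uniformly close to the identity, and its purpose is to hide from the mollifier the region where the extension would violate the boundary condition. We use the same four operations. In our case, the distortion hides the \emph{directions} in which the extension is too steep.

The construction has the following stages. Let $u$ be a $1$-Lipschitz map from a compact set $M$ into a Banach space. We extend $u$ and interpolate it on a very fine mesh. This gives finite rank and spoils the Lipschitz constant. By a separation argument, it suffices to repair the Lipschitz constant on average with respect to one given measure $\mu$ on $M$. Such a measure has tangent spaces $T(x)$, and $M$ has asymptotically no holes along them. We then mollify with a matrix-valued radius that follows $T(x)$. This mollifier only samples points very close to $M$, so it restores the constant $1$ in the tangential directions. Finally, we pull back along a distortion whose Jacobian is close to a projection onto $T(x)$, which removes the other directions.

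The only loss is the norm of that projection. For a subspace $V\subseteq X$, let $\lambda(V,X)$ be the least norm of a linear projection of $X$ onto $V$, and put $\lambda(X):=\sup_V\lambda(V,X)$.

\begin{theorem}\label{thm:main}
Let $X$ be a real normed space of finite dimension $n\geq1$ and let $M\subseteq X$ be non-empty. Then $\F(M)$ has the $\lambda(X)$-bounded approximation property. In particular, if $X$ is Euclidean or $n\le2$, then $\F(M)$ has the metric approximation property.
\end{theorem}

For $n\ge2$ we have $\lambda(X)\le\sqrt{n-1}$ by the Kadets--Snobar theorem \cite{KS}. We do not decide whether the constant $1$ can always be reached for non-Euclidean norms in dimension $n\ge3$. We do show that $\lambda(X)$ is optimal in the smooth approximation theorem behind Theorem~\ref{thm:main}.

Several ingredients have a history of their own. A map close to the identity is combined with convolution and interpolation already in \cite{PS}, where it pushes a neighborhood of $M$ into $M$. Tangent spaces of measures, defined by duality, go back to Bouchitt\'e, Buttazzo, and Seppecher \cite{BBS}. Our variant is related to Weaver's derivations \cite{Weaver} and to the decomposability bundle of Alberti and Marchese \cite{AM}. Small perturbations that change the derivative only in non-tangential directions are central in \cite{AM} and in the work of Bate \cite{Bate}. Sections~\ref{sec:tangent} and~\ref{sec:distortion} contain elementary versions of these ideas, with direct proofs.
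\medskip

Finite element techniques also resolve the second question. In analogy with the bulge that is attached to the domain in \cite{Licht}, we attach to $M$ the nodes of a mesh graded towards $M$. The enlarged set carries a hierarchical basis in the sense of Yserentant \cite{Yserentant}, and the enlargement does not change the free space of an infinite set up to isomorphism. The following result was known for $M=\R^n$ \cite{HP} and for sets with non-empty interior \cite{Kaufmann}, among other special cases.

\begin{theorem}\label{thm:basis}
For every non-empty subset $M$ of a finite-dimensional real normed space, $\F(M)$ has a Schauder basis.
\end{theorem}

We proceed in the following order. Section~\ref{sec:prelim} collects background material. Section~\ref{sec:tangent} treats tangent spaces of measures. The distortion is built in Section~\ref{sec:distortion} and the mollifier in Section~\ref{sec:mollifier}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:approx} and Theorem~\ref{thm:basis} in Section~\ref{sec:basis}. Section~\ref{sec:applications} gives applications and the optimality statement.

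\section{Lipschitz Maps and Free Spaces}\label{sec:prelim}

This section fixes the notation and states the known results on which we rely.

\subsection{Notation}
We write $X=(\R^n,\|\cdot\|)$. The symbol $\|\cdot\|$ also denotes the norm of a real Banach space $Y$ and the norm of linear maps from $X$ to $X$ or to $Y$. The Euclidean norm of vectors and the Euclidean operator norm of matrices are written $|\cdot|$, and $B$ is the closed Euclidean unit ball. The Lipschitz constant of $u$ over a set $O$ is $\Lip(u,O)$. A map into $Y$ has \emph{finite rank} if its range spans a finite-dimensional subspace. For the set $M$ under consideration we put
\[
 d(x):=\inf_{z\in M}|x-z| .
\]
We fix a smooth function $\omega\ge0$ with support in $B$ and unit integral.

\subsection{Free Spaces}
Let $M$ be a metric space with base point $0$. The Lipschitz functions that vanish at $0$, normed by their Lipschitz constant, form a Banach space $\Lip_0(M)$. The space $\F(M)$ is the closed span of the evaluations $\delta(x)$, $x\in M$, in the dual of $\Lip_0(M)$. We use the following standard facts \cite{GK,Weaver}.

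The map $\delta:M\to\F(M)$ is an isometry, and $\F(M)^*=\Lip_0(M)$. Every Lipschitz map $\Phi:M\to Y$ with $\Phi(0)=0$ has a unique \emph{linearization} $\F(M)\to Y$, which sends $\delta(x)$ to $\Phi(x)$ and has norm $\Lip(\Phi,M)$. By McShane's theorem, real-valued functions extend from subsets with the same Lipschitz constant. Hence $\F(M')\subseteq\F(M)$ isometrically when $0\in M'\subseteq M$. Completing $M$ or changing the base point gives an isometric free space, and a bi-Lipschitz change of metric gives an isomorphic one.

A separable Banach space has the \emph{$\lambda$-bounded approximation property} if its identity is the pointwise limit of a sequence of finite-rank operators of norm at most $\lambda$. For $\lambda=1$ this is the \emph{metric approximation property}.

\subsection{Extension and Interpolation}
We need the vector-valued form of Whitney's extension theorem.

\begin{lemma}[\cite{JLS}]\label{lem:whitney}
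There is $L_E\geq1$, depending only on $n$, such that every $1$-Lipschitz map from a subset of $X$ into a Banach space has an $L_E$-Lipschitz extension to $X$. \qed
\end{lemma}

For $k\ge0$, the hyperplanes $x_i\in2^{-k}\mathbb Z$ and $x_i-x_j\in2^{-k}\mathbb Z$, $i\ne j$, cut $\R^n$ into the \emph{Freudenthal triangulation} $\mathcal T_k$. It has the vertex set $2^{-k}\mathbb Z^n$, its simplices have diameter $\sqrt n\,2^{-k}$, and $\mathcal T_{k+1}$ refines $\mathcal T_k$. Let $I_k$ be the piecewise affine nodal interpolant. Every $n$-simplex has an edge parallel to each coordinate axis, so the partial derivatives of $I_kg$ are difference quotients of $g$. If $g$ is $L$-Lipschitz for the Euclidean norm, with values in any Banach space, it follows that
\begin{equation}\label{eq:interp}
 I_kg \text{ is $\sqrt n\,L$-Lipschitz for that norm},
 \qquad
 \sup\|I_kg-g\|\le\sqrt n\,2^{-k}L .
\end{equation}

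\begin{lemma}\label{lem:rough}
Let $M\subseteq X$ be compact and let $u:M\to Y$ be $1$-Lipschitz. There exist $L>0$ and smooth finite-rank maps $U_h:\R^n\to Y$, $0<h\le1$, such that $\|DU_h\|\le L$ over $\R^n$ and $\|U_h-u\|\le Lh$ over $M$. Moreover, for every $\ell\in Y^*$ with $\|\ell\|\le1$ there is a $1$-Lipschitz function $F:X\to\R$ with
\begin{equation}\label{eq:compare}
 |\ell(U_h(x))-F(x)|\le L\,(h+d(x)),\qquad x\in\R^n .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:whitney} and a cut-off give a Lipschitz extension $U$ of $u$ with compact support. Choose $k$ with $2^{-k}\le h$, and let $U_h$ be the convolution of $I_kU$ with $h^{-n}\omega(\cdot/h)$. Only finitely many nodal values of $U$ are non-zero, so $U_h$ has finite rank. By \eqref{eq:interp}, both $\|DU_h\|$ and $h^{-1}\|U_h-U\|$ are bounded independently of $h$. Let $F$ be a McShane extension of $\ell\circ u$. The functions $\ell\circ U$ and $F$ agree over $M$, and their Lipschitz constants are bounded independently of $\ell$. This gives \eqref{eq:compare}.
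\end{proof}

\section{Tangent Spaces of Measures}\label{sec:tangent}

Here we associate a field of subspaces to a measure and show that $M$ is asymptotically dense along these subspaces. In Sections~\ref{sec:tangent}--\ref{sec:mollifier}, the set $M\subseteq X$ is compact and non-empty, and $\mu$ is a non-negative Borel measure on $M$ with $\mu(M)\le1$.

\subsection{Definition by Duality}
A \emph{null sequence} is a sequence of functions $\varphi_j\in C^\infty(\R^n)$ that converges to zero uniformly and has uniformly bounded gradients. Let $\mathcal N_0\subseteq L^2(\mu;\R^n)$ be the linear space of all norm limits of $\nabla\varphi_j$ along null sequences, and let $\mathcal N$ be its closure.

\begin{lemma}\label{lem:tangent}
There is a Borel field of Euclidean orthogonal projections $P(x)$, $x\in M$, with ranges $T(x)\subseteq\R^n$, such that
\begin{equation}\label{eq:normal}
 \mathcal N=\{\,\xi\in L^2(\mu;\R^n) : \xi(x)\perp T(x)\text{ for $\mu$-almost every }x\,\}.
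\end{equation}
If $v\in L^2(\mu;\R^n)$ satisfies $v(x)\in T(x)$ almost everywhere, then
\begin{equation}\label{eq:closable}
 \lim_{j\to\infty}\int v\cdot\nabla\varphi_j\dif\mu=0
 \quad\text{for every null sequence }(\varphi_j).
\end{equation}
\end{lemma}

\begin{proof}
If $(\varphi_j)$ is a null sequence and $\chi\in C_c^\infty(\R^n)$, then $(\chi\varphi_j)$ is a null sequence and $\nabla(\chi\varphi_j)-\chi\nabla\varphi_j\to0$ uniformly. Thus $\mathcal N$ is invariant under multiplication by $\chi$. By dominated convergence it is invariant under multiplication by all bounded Borel functions. These multiplications are self-adjoint, so they commute with the orthogonal projection $\mathcal P$ onto $\mathcal N^\perp$. Hence $\mathcal P$ is the multiplication by the matrix field $P$ whose columns are the images under $\mathcal P$ of the constant coordinate fields. From $\mathcal P^2=\mathcal P=\mathcal P^*$ we get $P^2=P=P^{\mathsf T}$ almost everywhere. We put $P=0$ on the exceptional set, and \eqref{eq:normal} follows.

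Convex combinations of the tails of a null sequence form a null sequence again. By Mazur's lemma, every weak subsequential limit of $(\nabla\varphi_j)$ in $L^2(\mu;\R^n)$ therefore lies in $\mathcal N_0$. Since this sequence is bounded and $v\in\mathcal N^\perp$, we obtain \eqref{eq:closable}.
\end{proof}

\subsection{Inscribed Subspaces}
We call a subspace $V\subseteq\R^n$ \emph{inscribed} in a set $M$ if there are $x\in M$ and $r_j\downarrow0$ such that
\[
 \lim_{j\to\infty}\ \sup_{v\in V\cap B}\frac{d(x+r_jv)}{r_j}=0 .
\]
We let $\lambda_M$ be the supremum of $1$ and of the numbers $\lambda(V,X)$ for inscribed $V$. These definitions also apply to non-compact sets. We have $1\le\lambda_M\le\lambda(X)$, and $\lambda_{M'}\le\lambda_M$ when $M'\subseteq M$.

\begin{theorem}\label{thm:holes}
The functions
\begin{equation}\label{eq:eta}
 \eta_r(x):=\frac1r\int_B d\big(x+rP(x)y\big)\dif y
\end{equation}
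converge to zero in $L^1(\mu)$ as $r\downarrow0$. In particular, $T(x)$ is inscribed in $M$ for $\mu$-almost every $x$.
\end{theorem}

\begin{remark}
The proof uses each hole of $M$ to build a small function that increases in a given direction over $M$ and decreases only inside the hole. If there were many holes in tangential directions, these functions would contradict \eqref{eq:closable}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
Fix $y\in B$ and write $v(x):=P(x)y$. Since $d(x+rv(x))\le r$ for $x\in M$, Fubini's theorem and dominated convergence reduce the first claim to
\begin{equation}\label{eq:holes}
 \lim_{r\downarrow0}\frac1r\int d(x+rv(x))\dif\mu(x)=0 .
\end{equation}
Let $\theta,\tau\in(0,1)$. Choose a continuous field $w:M\to B$ with $\int|v-w|\dif\mu\le\tau$, and let $m$ be its modulus of continuity. Put
\[
 G_r:=\{\,x\in M : d(x+rw(x))\ge2\theta r\,\}.
\]
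Let $Z_r$ be a maximal subset of $G_r$ whose points have mutual Euclidean distances at least $\theta r$. Fix a smooth function $b:\R^n\to[0,1]$ that equals $1$ over $B$ and vanishes for $|x|\ge2$. For $z\in Z_r$ we define
\[
 \varphi_z(x):=\int_0^r b\Big(\frac{x-z-tw(z)}{\theta r}\Big)\dif t,
 \qquad
 \varphi^r:=\sum_{z\in Z_r}\varphi_z .
\]
The function $\varphi_z$ is supported in $z+3rB$, and it satisfies $|\varphi_z|\le r$ and $|\nabla\varphi_z|\le\theta^{-1}\sup|\nabla b|$. The overlap of these supports is bounded in terms of $n$ and $\theta$. Hence
\begin{equation}\label{eq:null}
 |\varphi^r|\le C_\theta r,
 \qquad
 \sum_{z\in Z_r}|\nabla\varphi_z|\le C_\theta,
\end{equation}
where $C_\theta$ depends only on $n$, $b$, and $\theta$. The fundamental theorem of calculus gives
\[
 w(z)\cdot\nabla\varphi_z(x)
 =b\Big(\frac{x-z}{\theta r}\Big)-b\Big(\frac{x-z-rw(z)}{\theta r}\Big).
\]
For $x\in M$ the last term vanishes, because $z\in G_r$. By the maximality of $Z_r$, the first terms add up to at least $1$ over $G_r$. Replacing $w(z)$ by $v(x)$ and using \eqref{eq:null}, we find
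\[
 v(x)\cdot\nabla\varphi^r(x)\ge\mathbf 1_{G_r}(x)-C_\theta\big(|v(x)-w(x)|+m(3r)\big),
 \qquad x\in M .
\]
By \eqref{eq:null}, the functions $\varphi^r$ form a null sequence along every sequence $r\downarrow0$. So \eqref{eq:closable} yields $\limsup_{r\downarrow0}\mu(G_r)\le C_\theta\tau$. Over $M$ we have
\[
 r^{-1}d(x+rv(x))\le|v(x)-w(x)|+2\theta+\mathbf 1_{G_r}(x).
\]
The upper limit in \eqref{eq:holes} is therefore at most $\tau+2\theta+C_\theta\tau$. We let $\tau\to0$ and then $\theta\to0$ to obtain \eqref{eq:holes}.

For the second claim, choose $r_j\downarrow0$ such that $\eta_{r_j}(x)\to0$ almost everywhere. For such $x$, the non-negative functions $y\mapsto r_j^{-1}d(x+r_jP(x)y)$ are uniformly Lipschitz, and their integrals over $B$ tend to zero. Thus they tend to zero uniformly over $B$.
\end{proof}

We redefine $P:=0$ on a Borel null set, so that $T(x)$ is inscribed for every $x\in M$.

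\section{Distortion of Transversal Directions}\label{sec:distortion}

We now construct the distortions. They move points as little as we wish, while their Jacobians collapse $\R^n$ onto $T(x)$ up to a small error in $L^1(\mu)$. In contrast to the distortion in \cite{Licht}, they need not be invertible.

\begin{theorem}\label{thm:distortion}
Let $\tau\in(0,1)$. There exist a Borel field of linear projections $\Pi(x)$ onto $T(x)$ with $\|\Pi(x)\|\le\lambda_M+\tau$, and smooth maps $\Dist_j:\R^n\to\R^n$, such that
\begin{subequations}
\begin{gather}
 \sup_j\Lip(\Dist_j,\R^n)<\infty,
 \qquad
 \lim_{j\to\infty}\sup_{x\in\R^n}\|\Dist_j(x)-x\|=0,\label{eq:dist1}\\
 \limsup_{j\to\infty}\int\|D\Dist_j-\Pi\|\dif\mu\le\tau .\label{eq:dist2}
\end{gather}
\end{subequations}
\end{theorem}

\begin{constants}
The Lipschitz bound in \eqref{eq:dist1} may depend on $\mu$ and $\tau$. It will only be used to justify dominated convergence.
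\end{constants}

\begin{proof}
We identify subspaces with their orthogonal projections, so that they form a separable metric space. Let $V_0$ be inscribed, and let $\Pi_0$ be a projection onto $V_0$ with $\|\Pi_0\|\le\lambda_M$. For $V$ near $V_0$, the restriction $\Pi_0|_V:V\to V_0$ is invertible, and $(\Pi_0|_V)^{-1}\Pi_0$ is a projection onto $V$ that depends continuously on $V$. Its norm is less than $\lambda_M+\tau$ over an open neighborhood of $V_0$. Countably many of these neighborhoods cover the set of inscribed subspaces. We define $\Pi(x)$ by means of the first one that contains $T(x)$.

The matrix $\Id-\Pi(x)$ vanishes on $T(x)$, so its rows are orthogonal to $T(x)$. By \eqref{eq:normal}, the rows of $\Id-\Pi$ belong to $\mathcal N$. Hence there is a matrix field $\Xi$ with rows in $\mathcal N_0$ such that $\int\|\Id-\Pi-\Xi\|\dif\mu\le\tau$. For each $i$ we choose a null sequence $(\varphi^i_j)_j$ whose gradients converge in $L^2(\mu;\R^n)$ to the $i$-th row of $\Xi$. The maps
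\[
 \Dist_j(x):=x-\big(\varphi_j^1(x),\dots,\varphi_j^n(x)\big)
\]
satisfy \eqref{eq:dist1} and \eqref{eq:dist2}.
\end{proof}

\section{Mollification along Tangent Spaces}\label{sec:mollifier}

The mollifier in \cite{CW,Licht} averages the pullbacks along the maps $x\mapsto x+\varrho(x)y$ with a scalar radius $\varrho$. In this section we replace $\varrho(x)$ by a matrix that is close to $rP(x)$.

\begin{theorem}\label{thm:mollifier}
Let $u:M\to Y$ be $1$-Lipschitz. There is $C>0$ with the following property. For every $\tau\in(0,1)$ there exist $r_0>0$ and, for $0<r<r_0$, smooth finite-rank maps $\Psi_r:\R^n\to Y$ and Borel functions $e_r:M\to[0,\infty)$ such that
\begin{subequations}
\begin{gather}
 \sup_{\R^n}\|D\Psi_r\|\le C,
 \qquad
 \sup_M\|\Psi_r-u\|\le Cr,
 \qquad
 \int e_r\dif\mu\le C\tau,\label{eq:moll1}\\
 \|D\Psi_r(x)v\|\le(1+e_r(x))\,\|v\|,
 \qquad x\in M,\quad v\in T(x).\label{eq:moll2}
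\end{gather}
\end{subequations}
\end{theorem}

\begin{constants}
Here and in the proof, $C$ depends only on $X$, on $\omega$, and on the constant $L$ of Lemma~\ref{lem:rough}. It is independent of $\mu$, $\tau$, and $r$.
\end{constants}

\begin{proof}
Choose a smooth matrix field $A:\R^n\to\R^{n\times n}$ with compact support such that $|A|\le1$ and $\int|A-P|\dif\mu\le\tau$. Write $L_A:=1+\Lip(A,\R^n)$. For $0<r<1/L_A$ we put $U:=U_{r^2}$, as in Lemma~\ref{lem:rough}, and define
\[
 \Psi_r(x):=\int_B\omega(y)\,U\big(x+rA(x)y\big)\dif y,
 \qquad
 G(x):=\int_B\omega(y)\,DU\big(x+rA(x)y\big)\dif y .
\]
The map $\Psi_r$ is smooth and has finite rank. We have $\|G\|\le L$, and the chain rule gives
\begin{equation}\label{eq:chain}
 \|D\Psi_r(x)-G(x)\|\le CrL_A .
\end{equation}
This proves the first bound in \eqref{eq:moll1}. The second follows from $\|\Psi_r-U\|\le Cr$ and Lemma~\ref{lem:rough}.

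Fix $x\in M$ and $v\in T(x)$, and abbreviate $A=A(x)$, $P=P(x)$, and $G=G(x)$. The derivative of $y\mapsto U(x+rAy)$ in the direction $v$ is $r\,DU(x+rAy)Av$. Integration by parts yields
\[
 GAv=-\frac1r\int_B\partial_v\omega(y)\,U(x+rAy)\dif y .
\]
Let $\ell\in Y^*$ with $\|\ell\|\le1$, and let $F$ be as in \eqref{eq:compare}. The function $y\mapsto F(x+rAy)$ is Lipschitz, and its derivative in the direction $v$ is bounded by $r\|Av\|$. Another integration by parts shows that
\[
 \Big|\frac1r\int_B\partial_v\omega(y)\,F(x+rAy)\dif y\Big|\le\|Av\| .
\]
We compare the last two displays by means of \eqref{eq:compare} and take the supremum over $\ell$. This gives
\begin{equation}\label{eq:key}
 \|GAv\|\le\|Av\|+C\|v\|\Big(r+\frac1r\int_Bd(x+rAy)\dif y\Big).
\end{equation}
Since $Pv=v$, we have $\|Av-v\|\le C|A-P|\,\|v\|$. Furthermore,
\[
 d(x+rAy)\le d(x+rPy)+r|A-P|,\qquad y\in B .
\]
Together with \eqref{eq:chain} and \eqref{eq:key}, these inequalities give \eqref{eq:moll2} with
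\[
 e_r(x):=C\big(|A(x)-P(x)|+rL_A+\eta_r(x)\big).
\]
By Theorem~\ref{thm:holes}, the third bound in \eqref{eq:moll1} holds for all sufficiently small $r$.
\end{proof}

\begin{remark}
The function $F$ depends non-linearly on $\ell\circ u$. This does no harm, because $F$ enters only the estimate and not the definition of $\Psi_r$.
\end{remark}

\section{Finite-Rank Approximation}\label{sec:approx}

We now combine the mollifier with the distortion and pass from averaged bounds to uniform bounds. The result is a smooth approximation theorem, from which Theorem~\ref{thm:main} follows by linearization.

\begin{theorem}\label{thm:approx}
Let $M\subseteq X$ be compact and non-empty, let $Y$ be a Banach space, let $u:M\to Y$ be $1$-Lipschitz, and let $\epsilon>0$. There exist a smooth finite-rank map $\Phi:\R^n\to Y$ and an open set $O\supseteq M$ such that
\[
 \sup_M\|\Phi-u\|<\epsilon,
 \qquad
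 \Lip(\Phi,O)\le\lambda_M+\epsilon .
\]
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of smooth finite-rank maps $\Phi:\R^n\to Y$ with $\sup_M\|\Phi-u\|<\epsilon$. It is convex, and it is non-empty by Lemma~\ref{lem:rough}. Let $S$ be the unit sphere of $X$. For $\Phi\in\mathcal A$ we define the continuous function
\[
 q_\Phi(x,y,v):=\Big\|\int_0^1D\Phi\big(y+t(x-y)\big)v\dif t\Big\|,
 \qquad x,y\in\R^n,\quad v\in S,
\]
which is convex in $\Phi$. We consider it over the compact set
\[
 W:=\{\,(x,y,v)\in M\times M\times S : x-y=\|x-y\|\,v\,\}.
\]
Let $\Delta\subseteq W$ be the part where $x=y$. Over $\Delta$ we have $q_\Phi=\|D\Phi(x)v\|$, and over $W\setminus\Delta$ we have $q_\Phi=\|\Phi(x)-\Phi(y)\|/\|x-y\|$.

It suffices to find $\Phi\in\mathcal A$ with
\begin{equation}\label{eq:goal}
 \max_Wq_\Phi<\lambda_M+\epsilon .
\end{equation}
Indeed, suppose that no neighborhood $O$ works for this $\Phi$. Then there are pairs $x_j\ne y_j$ with $d(x_j)+d(y_j)\to0$ whose difference quotients exceed $\lambda_M+\epsilon$. A limit point of $(x_j,y_j,(x_j-y_j)/\|x_j-y_j\|)$ lies in $W$ and contradicts \eqref{eq:goal}.

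Assume that \eqref{eq:goal} fails for all $\Phi\in\mathcal A$. Then the convex set
\[
 \{\,g\in C(W) : g\ge q_\Phi\text{ for some }\Phi\in\mathcal A\,\}
\]
is disjoint from the open convex set $\{g\in C(W):\max g<\lambda_M+\epsilon\}$. By the theorems of Hahn--Banach and Riesz, a non-zero measure $\nu$ on $W$ separates the two sets. The second set is stable under subtracting non-negative functions, so $\nu$ can be taken to be a probability measure, and
\begin{equation}\label{eq:separation}
 \int_Wq_\Phi\dif\nu\ge\lambda_M+\epsilon,\qquad\Phi\in\mathcal A .
\end{equation}
Let $\mu$ be the image of $\nu|_\Delta$ under $(x,x,v)\mapsto x$. We fix $\tau\in(0,1)$ and apply Theorems~\ref{thm:distortion} and~\ref{thm:mollifier} to this measure.

As $r\downarrow0$, the functions $q_{\Psi_r}$ are uniformly bounded. Over $W\setminus\Delta$ they converge pointwise to the difference quotients of $u$, which are at most $1$. We can thus fix $r<r_0$ such that $\Psi:=\Psi_r$ belongs to $\mathcal A$ and
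\[
 \int_{W\setminus\Delta}q_\Psi\dif\nu\le\nu(W\setminus\Delta)+\tau .
\]
Now put $\Phi_j:=\Psi\circ\Dist_j$. By \eqref{eq:dist1}, these maps are uniformly Lipschitz and converge uniformly to $\Psi$. Hence $\Phi_j\in\mathcal A$ for large $j$, and dominated convergence gives
\begin{equation}\label{eq:offdiagonal}
 \lim_{j\to\infty}\int_{W\setminus\Delta}q_{\Phi_j}\dif\nu\le\nu(W\setminus\Delta)+\tau .
\end{equation}
For the integral over $\Delta$ we write
\[
 D\Phi_j=D\Psi\,\Pi+(D\Psi\circ\Dist_j)(D\Dist_j-\Pi)+(D\Psi\circ\Dist_j-D\Psi)\,\Pi .
\]
Since $\Pi(x)$ maps into $T(x)$, inequality \eqref{eq:moll2} bounds the norm of the first term by $(\lambda_M+\tau)(1+e_r)$. The second term is controlled by \eqref{eq:moll1} and \eqref{eq:dist2}. The third tends to zero uniformly over $M$. Therefore
\begin{equation}\label{eq:diagonal}
\begin{split}
 \limsup_{j\to\infty}\int_\Delta q_{\Phi_j}\dif\nu
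 &\le\limsup_{j\to\infty}\int\|D\Phi_j\|\dif\mu\\
 &\le(\lambda_M+\tau)\big(\nu(\Delta)+C\tau\big)+C\tau .
\end{split}
\end{equation}
We add \eqref{eq:offdiagonal} and \eqref{eq:diagonal} and use $\lambda_M\ge1$. The sum is at most $\lambda_M+C'\tau$, with $C'$ independent of $\tau$. For small $\tau$ this contradicts \eqref{eq:separation}.
\end{proof}

The next theorem contains Theorem~\ref{thm:main}, because $\lambda_M\le\lambda(X)$. Note that $\lambda(X)=1$ for Euclidean $X$ by orthogonal projection, and for $n\le2$ by the Hahn--Banach theorem.

\begin{theorem}\label{thm:bap}
For every non-empty $M\subseteq X$, the space $\F(M)$ has the $\lambda_{\overline M}$-bounded approximation property.
\end{theorem}

\begin{proof}
We may assume that $M$ is closed and has the origin as its base point. It suffices to find finite-rank operators $S_j$ with $\limsup\|S_j\|\le\lambda_M$ and $S_j\delta(x)\to\delta(x)$ for all $x\in M$. Such operators converge pointwise to the identity, and they can be rescaled to have norm at most $\lambda_M$.

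If $M$ is compact, we apply Theorem~\ref{thm:approx} to $Y=\F(M)$ and $u=\delta$. The linearization of $\Phi-\Phi(0)$ has finite rank and norm at most $\lambda_M+\epsilon$, and it moves each $\delta(x)$ by less than $2\epsilon$.

For general $M$ we use a logarithmic cut-off in the spirit of \cite{Kalton}. Let $R>1$. We put $\chi(x):=2-\log\|x\|/\log R$ for $R\le\|x\|\le R^2$, and we continue $\chi$ by $1$ inside and by $0$ outside this shell. For $x,y\in M$ with $0<\|y\|\le\|x\|$ we have
\[
 \|\chi(x)\delta(x)-\chi(y)\delta(y)\|
 \le\|x-y\|+\frac{\|y\|}{\log R}\log\frac{\|x\|}{\|y\|}
 \le\Big(1+\frac1{\log R}\Big)\|x-y\| ,
\]
and the resulting bound is clear for $y=0$. So the linearization of $\chi\delta$ has norm at most $1+1/\log R$. It fixes $\delta(x)$ for $\|x\|\le R$, and it maps into $\F(M_R)$, where $M_R:=\{x\in M:\|x\|\le R^2\}$. We compose it with the operator obtained above for the compact set $M_R$, use $\lambda_{M_R}\le\lambda_M$, and let $R\to\infty$ and $\epsilon\to0$.
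\end{proof}

\section{Hierarchical Bases over Graded Meshes}\label{sec:basis}

This section proves Theorem~\ref{thm:basis}. The statement is invariant under isomorphisms, so we use the Euclidean norm throughout. Until the last subsection, $M$ is an infinite compact subset of the cube $Q:=[0,1]^n$.

\subsection{Active Nodes}
A \emph{node} is a point of $Q$ with dyadic coordinates. Its \emph{level} is the least $k\geq0$ with $z\in2^{-k}\mathbb Z^n$. For a node $z$ of level $k$ we put $h_z:=2^{-k}$, and we let $\phi_z$ be the hat function of $z$ with respect to $\mathcal T_k$. If $k\ge1$, then $z$ is the midpoint of an edge of $\mathcal T_{k-1}$ in $Q$. The endpoints $z^\pm$ of that edge arise by adding $\pm h_z$ to all coordinates of $z$ that are odd multiples of $h_z$.

We put $K:=2\sqrt n$ and call a node $z$ \emph{active} if
\[
 d(z)\le Kh_z .
\]
All nodes of level $0$ are active. If $z$ is active and has positive level, then $z^\pm$ are active too, since
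\[
 d(z^\pm)\le(K+\sqrt n)h_z\le2Kh_z\le Kh_{z^\pm}.
\]
Let $\Gamma$ be the countable set of active nodes outside $M$, and put $M^+:=M\cup\Gamma$. For $x\in M$ and $k\ge0$, a nearest node of level at most $k$ is active. Hence the active nodes are dense in $M^+$.

\begin{lemma}\label{lem:hierarchical}
The space $\F(M^+)$ has a Schauder basis.
\end{lemma}

\begin{constants}
The basis constant is at most $\sqrt n+2n(n+1)$.
\end{constants}

\begin{proof}
We take the corner $0$ of $Q$ as the base point. For each active node $z\ne0$ we define an element of $\F(M^+)$ by
\[
 c_z:=
 \begin{cases}
  \delta(z)&\text{if $z$ has level }0,\\
  \delta(z)-\tfrac12\delta(z^+)-\tfrac12\delta(z^-)&\text{otherwise.}
 \end{cases}
\]
By induction over the level, the span of these elements contains $\delta(z)$ for every active $z$. It is therefore dense in $\F(M^+)$.

We have $\langle\phi_z,c_z\rangle=1$, and $\langle\phi_{z'},c_z\rangle=0$ for $z'\ne z$. Indeed, if $z'$ has a smaller level than $z$, then $\phi_{z'}$ is affine over the edge $[z^-,z^+]$. Otherwise $\phi_{z'}$ vanishes at all nodes that occur in $c_z$.

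Enumerate the non-zero active nodes $z_1,z_2,\dots$ by non-decreasing level. It remains to bound the partial sum operators
\[
 S_m\gamma:=\sum_{i\le m}\langle\phi_{z_i},\gamma\rangle\,c_{z_i}
\]
uniformly in $m$. Let $f\in\Lip_0(M^+)$ have norm at most $1$, and extend it to a $1$-Lipschitz function over $\R^n$. Then $S_m^*f$ is the restriction to $M^+$ of
\[
 g:=\sum_{i\le m}\langle f,c_{z_i}\rangle\,\phi_{z_i}.
\]
The numbers $\langle f,c_z\rangle$ now make sense for all nodes. With $I_{-1}:=0$, the sum of $\langle f,c_z\rangle\phi_z$ over \emph{all} nodes of level $j$ equals $I_jf-I_{j-1}f$ over $Q$. We have $|\langle f,c_z\rangle|\le\sqrt n\,h_z$ and $|\nabla\phi_z|\le\sqrt n/h_z$. Over a simplex of $\mathcal T_j$, at most $n+1$ hat functions of level $j$ are non-zero. So any sum of such terms from a single level has gradient at most $n(n+1)$.

Let $k$ be the level of $z_m$, and let $x\in Q$ be interior to an $n$-simplex of $\mathcal T_k$. A node $z$ of level $j\le k$ contributes near $x$ only if $|z-x|\le\sqrt n\,2^{-j}$. All these nodes are active if $d(x)\le\sqrt n\,2^{-j}$, and none of them is active if $d(x)>3\sqrt n\,2^{-j}$. Let $j_0\in\{0,1,\dots,\infty\}$ be the supremum of the levels that satisfy the first condition, and put $j_1:=\min\{j_0,k-1\}$. Near $x$, the sum $g$ contains all terms of level at most $j_1$, and no term of level greater than $\min\{j_0+2,k\}\le j_1+2$. With \eqref{eq:interp} we get
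\[
 |\nabla g(x)|\le|\nabla I_{j_1}f(x)|+2n(n+1)\le\sqrt n+2n(n+1).
\]
Since $g$ is continuous and piecewise affine over the convex set $Q$, the same number bounds $\Lip(g,Q)$, and hence $\|S_m\|$.
\end{proof}

\subsection{Removal of the Additional Nodes}
The nodes in $\Gamma$ are separated in proportion to their distance from $M$. For this reason they contribute only a copy of $\ell^1(\Gamma)$.

\begin{lemma}\label{lem:splitting}
The space $\F(M^+)$ is isomorphic to $\F(M)\oplus\ell^1(\Gamma)$.
\end{lemma}

\begin{proof}
We now choose the base point in $M$. Two distinct nodes $z,z'\in\Gamma$ lie in a common lattice of width $\min\{h_z,h_{z'}\}$, so
\[
 K|z-z'|\ge\min\{d(z),d(z')\}\ge\max\{d(z),d(z')\}-|z-z'| .
\]
Hence the open balls with centers $z\in\Gamma$ and radii $d(z)/(2K+2)$ are pairwise disjoint. They are also disjoint from $M$. Let $(\mathbf e_z)$ be the unit vectors of $\ell^1(\Gamma)$, and define
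\[
 t(x):=\sum_{z\in\Gamma}\max\big\{0,\,d(z)-(2K+2)|x-z|\big\}\,\mathbf e_z .
\]
At most one term is non-zero at each point, so $t$ is Lipschitz. It vanishes over $M$, and $t(z)=d(z)\mathbf e_z$ for $z\in\Gamma$.

Let $E:M^+\to\F(M)$ be an $L_E$-Lipschitz extension of $\delta|_M$, as in Lemma~\ref{lem:whitney}. Let $J:\F(M^+)\to\F(M)\oplus\ell^1(\Gamma)$ be the linearization of $x\mapsto(E(x),t(x))$. Comparison with a nearest point of $M$ gives $\|\delta(z)-E(z)\|\le(1+L_E)d(z)$. Therefore
\[
 J'(\gamma,a):=\gamma+\sum_{z\in\Gamma}a_z\,\frac{\delta(z)-E(z)}{d(z)}
\]
defines a bounded operator in the opposite direction. By inspection, $J'J\delta(x)=\delta(x)$ for all $x\in M^+$. Conversely, $J\gamma=(\gamma,0)$ for $\gamma\in\F(M)$, and thus $J(\delta(z)-E(z))=(0,d(z)\mathbf e_z)$ for $z\in\Gamma$. So $J'$ is the inverse of $J$.
\end{proof}

\subsection{Arbitrary Subsets}
We use a theorem of C\'uth, Doucha, and Wojtaszczyk \cite{CDW}: the free space over any infinite metric space $M$ contains a complemented subspace isomorphic to $\ell^1$. It implies that
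\begin{equation}\label{eq:absorb}
 \F(M)\oplus\ell^1(\Gamma)\simeq\F(M)
 \quad\text{for every finite or countable set }\Gamma .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
We may assume that $M\subseteq\R^n$ is closed and infinite. If $M$ is bounded, we move it into $Q$ by a similarity. The claim then follows from Lemma~\ref{lem:hierarchical}, Lemma~\ref{lem:splitting}, and \eqref{eq:absorb}.

The unbounded case is reduced to the bounded one by an inversion; see \cite{AACD} for a general reduction of this kind. Let $M_1:=(M\times\{1\})\cup\{0\}\subseteq\R^{n+1}$. Adding an isolated point adds one dimension to the free space, so $\F(M_1)\simeq\F(M)$ by \eqref{eq:absorb}. Put $\iota(x):=x/|x|^2$ for $x\neq0$ and $\iota(0):=0$. The set $M_2:=\iota(M_1)$ is bounded. We use $0$ as the base point of both sets and consider the map
\[
 \kappa:M_2\to\F(M_1),\qquad x\mapsto|x|^2\,\delta(\iota(x)).
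\]
For $0<|y|\le|x|$, the identity $|\iota(x)-\iota(y)|=|x-y|/(|x||y|)$ gives
\[
 \|\kappa(x)-\kappa(y)\|
 \le|y|^2\,|\iota(x)-\iota(y)|+\big(|x|^2-|y|^2\big)\,|\iota(x)|
 \le3|x-y| .
\]
Moreover $\|\kappa(x)\|=|x|$, so $\kappa$ is $3$-Lipschitz. The same formula defines a $3$-Lipschitz map $M_1\to\F(M_2)$, and the two linearizations are mutually inverse. Hence $\F(M)\simeq\F(M_2)$, and the latter space has a Schauder basis.
\end{proof}

\section{Applications}\label{sec:applications}

We close with a reformulation in the language of approximation theory, a class of examples for general norms, and the optimality of Theorem~\ref{thm:approx}.

\subsection{Quasi-Interpolation without Loss}
Let $M$ be a compact subset of Euclidean $\R^n$ and let $\epsilon>0$. Then there are points $x_1,\dots,x_m\in M$ and functions $\psi_1,\dots,\psi_m\in C^\infty(\R^n)$ such that $\mathcal Qf:=\sum_if(x_i)\psi_i$ satisfies
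\[
 \Lip(\mathcal Qf,M)\le(1+\epsilon)\Lip(f,M),
 \qquad
 \sup_M|\mathcal Qf-f|\le\epsilon\Lip(f,M)
\]
for all Lipschitz functions $f:M\to\R$. To see this, assume $0\in M$ and apply Theorem~\ref{thm:approx} to $u=\delta$ with $\epsilon/2$. The resulting map $\Phi$ is a finite sum of smooth functions times elements of $\F(M)$. We replace these elements by sufficiently close finite combinations of evaluations and put $\mathcal Qf:=f(0)+\langle f-f(0),\Phi\rangle$.

\subsection{Sets of Dimension Less Than Two}
Let $X$ be arbitrary, and suppose that a subspace of dimension at least $2$ is inscribed in the closed set $M$. Then for every $\theta\in(0,1)$ some ball of some radius $r$ contains at least $c\,\theta^{-2}$ points of $M$ at mutual distances at least $\theta r$, where $c>0$ is independent of $\theta$. So the Assouad dimension of $M$ is at least $2$.

Lines are the ranges of projections of norm $1$. Theorem~\ref{thm:bap} therefore shows that $\F(M)$ has the metric approximation property for \emph{every} norm whenever $M$ has Assouad dimension less than $2$. This includes all bi-Lipschitz images in $X$ of the Sierpi\'nski carpet and of the Sierpi\'nski gasket.

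\subsection{Optimality of the Smooth Approximation}
Suppose that Theorem~\ref{thm:approx} holds in $X$, for all $M$, $Y$, $u$, and $\epsilon$, with a number $\Lambda$ in place of $\lambda_M$. We show that $\Lambda\ge\lambda(X)$.

Let $V\subseteq X$ be a non-zero subspace. Take $M:=V\cap B$ and $Y:=V$, and let $u$ be the inclusion. Let $H:X\to V$ be the mean value of $D\Phi$ over $M$ with respect to the Lebesgue measure of $V$. Then $\|H\|\le\Lambda+\epsilon$. The divergence theorem in $V$, applied to $\Phi-u$, gives $H|_V=\Id+O(\epsilon)$. Thus $(H|_V)^{-1}H$ is a projection onto $V$ of norm at most $\Lambda+O(\epsilon)$. Letting $\epsilon\to0$ gives $\lambda(V,X)\le\Lambda$.

By Kakutani's theorem \cite{Kakutani}, a real normed space of dimension at least $3$ is Euclidean if each of its two-dimensional subspaces is the range of a projection of norm $1$. Hence Theorem~\ref{thm:approx} holds with the constant $1$ for all compact subsets of $X$ if and only if $X$ is Euclidean or $n\le2$. This does not give a counterexample to the metric approximation property, which requires no bound outside $M$. For the remaining norms, Godefroy's question is left open.

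\begin{thebibliography}{99}

\bibitem{AM} G.~Alberti and A.~Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. \textbf{26} (2016), 1--66.

\bibitem{AACD} F.~Albiac, J.~L. Ansorena, M.~C\'uth, and M.~Doucha, \emph{Lipschitz algebras and Lipschitz-free spaces over unbounded metric spaces}, Int. Math. Res. Not. IMRN (2022).

\bibitem{AGPP} R.~J. Aliaga, C.~Gartland, C.~Petitjean, and A.~Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. \textbf{375} (2022), 3529--3567.

\bibitem{Bate} D.~Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. \textbf{224} (2020), 1--65.

\bibitem{BBS} G.~Bouchitt\'e, G.~Buttazzo, and P.~Seppecher, \emph{Energies with respect to a measure and applications to low dimensional structures}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 37--54.

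\bibitem{CW} S.~H. Christiansen and R.~Winther, \emph{Smoothed projections in finite element exterior calculus}, Math. Comp. \textbf{77} (2008), 813--829.

\bibitem{CDW} M.~C\'uth, M.~Doucha, and P.~Wojtaszczyk, \emph{On the structure of Lipschitz-free spaces}, Proc. Amer. Math. Soc. \textbf{144} (2016), 3833--3846.

\bibitem{Godefroy} G.~Godefroy, \emph{A survey on Lipschitz-free Banach spaces}, Comment. Math. \textbf{55} (2015), 89--118.

\bibitem{GK} G.~Godefroy and N.~J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003), 121--141.

\bibitem{GO} G.~Godefroy and N.~Ozawa, \emph{Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1681--1687.

\bibitem{HP} P.~H\'ajek and E.~Perneck\'a, \emph{On Schauder bases in Lipschitz-free spaces}, J. Math. Anal. Appl. \textbf{416} (2014), 629--646.

\bibitem{JLS} W.~B. Johnson, J.~Lindenstrauss, and G.~Schechtman, \emph{Extensions of Lipschitz maps into Banach spaces}, Israel J. Math. \textbf{54} (1986), 129--138.

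\bibitem{KS} M.~I. Kadets and M.~G. Snobar, \emph{Some functionals over a compact Minkowski space}, Math. Notes \textbf{10} (1971), 694--696.

\bibitem{Kakutani} S.~Kakutani, \emph{Some characterizations of Euclidean space}, Jpn. J. Math. \textbf{16} (1939), 93--97.

\bibitem{Kalton} N.~J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. \textbf{55} (2004), 171--217.

\bibitem{Kaufmann} P.~L. Kaufmann, \emph{Products of Lipschitz-free spaces and applications}, Studia Math. \textbf{226} (2015), 213--227.

\bibitem{LP} G.~Lancien and E.~Perneck\'a, \emph{Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. \textbf{264} (2013), 2323--2334.

\bibitem{Licht} M.~W. Licht, \emph{Smoothed projections and mixed boundary conditions}, Math. Comp. \textbf{88} (2019), 607--635.

\bibitem{PS} E.~Perneck\'a and R.~J. Smith, \emph{The metric approximation property and Lipschitz-free spaces over subsets of $\R^N$}, J. Approx. Theory \textbf{199} (2015), 29--44.

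\bibitem{ST} R.~J. Smith and F.~Talimdjioski, \emph{Lipschitz-free spaces over manifolds and the metric approximation property}, J. Math. Anal. Appl. (2023).

\bibitem{Weaver} N.~Weaver, \emph{Lipschitz algebras}, second ed., World Scientific, 2018.

\bibitem{Yserentant} H.~Yserentant, \emph{On the multi-level splitting of finite element spaces}, Numer. Math. \textbf{49} (1986), 379--412.

\end{thebibliography}

\end{document}
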